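\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,a4wide}
\usepackage{natbib}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\renewcommand{\L}{\mathbb L}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\title{Nonparametric Bayesian and minimax estimation\\ of pairwise Gibbs point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the interaction function and the activity of a pairwise Gibbs point process from one configuration in a cube of volume $n$, without assuming mixing, uniqueness of the Gibbs measure or finite range. Posterior concentration is obtained for a data-dependent distance between Papangelou intensities, and is then transferred to the $\L_2$-distance between interaction functions. The same tests show that the minimax rate for a $\beta$-smooth isotropic interaction is $n^{-\beta/(2\beta+1)}$ at every temperature, Lennard-Jones potentials included. They also allow a spatially varying activity to be estimated together with the interaction. As examples, a piecewise polynomial prior adapts to $\beta$ up to a logarithm, and a prior on step functions locates the radius of a Strauss process at the rate $\log n/n$.
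\end{abstract}

\section{Introduction}
This paper asks how accurately the pair interaction of a Gibbs point process can be learned from a single point pattern. We determine the minimax rate and give general conditions under which posterior distributions concentrate.

\subsection{Gibbs point processes}
Pairwise Gibbs processes are the basic model for particles, trees or cells that repel or attract each other. A configuration $X$ is a locally finite subset of $\R^d$, and $N(O)$ denotes its number of points in a set $O$. The parameter is $f=(z,g)$, where $z>0$ is the {\it activity} and $g=e^{-\varphi}\ge0$ is the {\it interaction function} of an even pair potential $\varphi$. The inverse temperature is absorbed in $\varphi$. The {\it Papangelou intensities} of a point $x$ and of a finite set $s$ are
\[
\lambda_f(x,X)=z(x)\prod_{y\in X}g(x-y),\qquad
\lambda_f(s,X)=\prod_{x\in s}\lambda_f(x,X)\prod_{\{x,y\}\subset s}g(x-y).
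\]
Let $\mu=\sum_{l\ge0}dx_1\cdots dx_l/l!$ be the Lebesgue--Poisson measure on finite configurations. The Gibbs process in a bounded window $W$ has the law $\P_f$ with $\mu$-density
\begin{equation}\label{dens}
p_f(X)=Z_f^{-1}\lambda_f(X,\emptyset),\qquad X\subset W.
\end{equation}
A {\it Gibbs measure on $\R^d$} is a law under which, for every bounded $O$, the conditional density of $X\cap O$ given $X\setminus O$ is proportional to $\lambda_f(\cdot,X\setminus O)$. There may be several such measures for the same $f$, and they need not mix; see \citet{Ruelle} and \citet{Dereudre}.

Most of the statistical theory is parametric. \citet{Mase} and \citet{Jensen} proved asymptotic normality of the maximum likelihood estimator under weak dependence. \citet{DL} proved its consistency in general, including for the Strauss radius and the Lennard-Jones model, and \citet{CL} studied pseudolikelihood for infinite range potentials.

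Nonparametric estimation of $g$ goes back to \citet{DGS}. Bayesian procedures were proposed by \citet{HP} and, with a varying activity, by \citet{BM}; we know of no consistency result for them. For stationary repulsive models of finite range, \citet{Morsli} studied the bias, variance and uniform convergence of a kernel estimator based on isolated pairs. The most complete results are due to \citet{BCC}, who prove consistency and asymptotic normality of a series estimator for stationary, locally stable models of finite range. They leave two problems open: infinite range models such as the Lennard-Jones model, and joint nonparametric estimation of $g$ and of a spatially varying activity. To our knowledge no minimax lower bound is available, even for finite range.

\subsection{Our contribution}
We address both problems and identify the minimax rate. In the model \eqref{dens} with $|W|=n$, a $\beta$-smooth isotropic interaction with any integrable polynomial tail can be estimated in $\L_2(\R^d)$ at the rate $n^{-\beta/(2\beta+1)}$. A matching lower bound holds locally, at any temperature and activity. An unknown $\alpha$-smooth activity adds the term $n^{-\alpha/(2\alpha+d)}$, and for repulsive interactions of finite range the resulting joint rate is minimax. If the tail is $O(|x|^{-3d/2})$, the upper bounds also hold for Gibbs measures on $\R^d$ seen through $W$. Finally, we prove a general concentration theorem for the posterior based on the exact likelihood \eqref{dens}.

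The strategy is the one devised by \citet{DRR} for Hawkes processes. They build tests from compensated counts, which separate parameters in a {\it random} distance between conditional intensities. They then pass to a deterministic norm by showing that, under each fixed alternative, the random distance is unlikely to be small; the signal is read on nearly empty windows. Their proofs use martingales and the cluster representation, neither of which is available here. Instead we condition on everything outside the nearly empty cells of a grid. Lemma~\ref{lem:exp} then replaces the martingale inequality, and exponential tilting replaces independence in Lemma~\ref{lem:transfer}.

Several other ideas are borrowed. Conditioning on part of a random field goes back to \citet{Besag}. \citet{DDDK} used conditioning on subsets of spins to estimate an Ising interaction matrix in Frobenius norm from one sample, in terms of metric entropy at the scale $1/n$; this is the closest lattice analogue of Lemma~\ref{lem:est}. Lemma~\ref{lem:exp} combines the exchangeable pairs of \citet{Chatterjee} with decoupling by a random subset \citep[Section~6.1]{Vershynin}. Variance lower bounds related to the one used in Lemma~\ref{lem:transfer} appear in \citet{DF} and \citet{FH}. Estimators are derived from tests in the spirit of \citet{Birge}.

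Some limitations remain. The minimax estimator searches an exponentially large net. The posterior results concern the model \eqref{dens} only. For infinite range, we do not claim that our rate for the activity is optimal.

\subsection{Overview of the paper}
Theorems~\ref{th:dn} and~\ref{th:L2} give posterior concentration in the random distance and in $\L_2$. Theorem~\ref{th:minimax} contains the minimax bounds, and Theorem~\ref{th:infinite} deals with infinite volume. Two priors are studied in Section~\ref{sec:priors}. All proofs are in Section~\ref{sec:proofs}.

\subsection{Notations and assumptions}\label{sec:notation}
Let $W=[0,n^{1/d})^d$. Fix $\gamma>d$ and $L>1$, and put $b(x)=(1+|x|)^{-\gamma}$ and $\underline g=(1-Lb)_+$. Fix also one of the following upper envelopes.
\begin{itemize}
\item[(S1)] {\it Repulsive case:} $\bar g=1$.
\item[(S2)] {\it Repulsive core:} for some $\delta>0$, $\bar g(x)=e^{-A}$ if $|x|\le\delta\sqrt d$ and $\bar g(x)=1+Lb(x)$ otherwise, where
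\[
A=4\sum_{j\in\Z^d}\psi_j,\qquad \psi_j=L\sup\{b(x):x\in\delta(j+[-1,1]^d)\}.
\]
\end{itemize}
The parameter space, assumed nonempty, is the convex set of measurable pairs
\[
\F=\{f=(z,g):\ z:W\to[1/L,L],\ g\text{ even},\ \underline g\le g\le\bar g\}.
\]
Zeros of $g$ are allowed and need not be known. Since $A=O(\delta^{-d})$, case (S2) contains, for suitable $L$ and $\delta$, any potential that is bounded below, is $O(|x|^{-\gamma})$ at infinity and satisfies $|x|^d\varphi(x)\to\infty$ at $0$. This covers hard cores with attraction and Lennard-Jones potentials, at all temperatures. We have $Z_f<\infty$ by \eqref{stab} below.

Let $R\ge1$ be such that $Lb(x)\le1/2$ for $|x|\ge R$. Choose a multiple $m$ of $3$ with $\ell:=n^{1/d}/m\in[8R,9R]$. The {\it cells} are $Q_k=\ell(k+[0,1)^d)$, $k\in\Z^d$, and those indexed by $\K=\{0,\dots,m-1\}^d$ partition $W$. The {\it core} $Q_k^\circ$ is the concentric cube of side $3\ell/4$; it lies at distance at least $R$ from $Q_k^c$. Let $\mathcal S_k$ be the set of configurations of at most two points in $Q_k^\circ$, and let $\langle\cdot,\cdot\rangle_k$ and $|\cdot|_k$ be the inner product and norm of $\L_2(\mathcal S_k,\mu)$. The random set of {\it good cells} is
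\[
G=\Big\{k\in\K:\ X\cap Q_k\in\mathcal S_k,\ \ \sum_{j\in\K}b(j-k)N(Q_j)\1_{N(Q_j)\ge3}\le K\Big\},
\]
where the constant $K$ is fixed in Lemma~\ref{lem:good}. Our stochastic (pseudo-)distance compares Papangelou intensities in the good cells:
\[
d_n^2(f,f')=\frac1n\sum_{k\in G}|q_k^f-q_k^{f'}|_k^2,\qquad q_k^f(s)=\lambda_f\big(s,(X\cap W)\setminus Q_k\big),\quad s\in\mathcal S_k.
\]
We write $\|\cdot\|_p$ for the $\L_p$-norms, and
\[
\|z\|_n^2=\frac1n\sum_{k\in\K}\int_{Q_k^\circ}z^2,\qquad \|u\|_b^2=\int_{\R^d}\frac{u^2}{b},\qquad \|f-f'\|_*^2=\|z-z'\|_n^2+\|g-g'\|_b^2.
\]
Covering numbers, with centres in $\F$, are denoted by $\mathcal N(\e,\cdot,\|\cdot\|_*)$.

Let $C^\beta$ be the usual H\"older space. We denote by $\mathcal H(\beta,\tau,B)$ the set of radial functions $u$ on $\R^d$ such that, for every $x$, the function $y\mapsto u(x+(1+|x|)y)$ has $C^\beta$-norm at most $B(1+|x|)^{-\tau}$ on $\{|y|\le1/2\}$. For the $(12,6)$ Lennard-Jones potential, $g-1$ and $\sqrt g-1$ belong to such a class with $\tau=6$, for every $\beta$. The dyadic shells are $\mathcal A_0=\{|x|<1\}$ and $\mathcal A_j=\{2^{j-1}\le|x|<2^j\}$, $j\geq1$.

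Throughout, $n$ is large. The positive constants $c$ and $C$ may change from line to line and depend only on the constants defining the classes and priors.

\section{Main results}
We begin with the Bayesian results, then turn to minimax rates and to examples.

\subsection{Posterior distribution}
We observe $X$ with law $\P_0=\P_{f_0}$, where $f_0=(z_0,g_0)\in\F$. Given a prior $\Pi$ on $\F$, the posterior is
\[
\Pi(\mathcal B\,|\,X)=\frac1{D_n}\int_{\mathcal B}\frac{p_f}{p_{f_0}}(X)\,d\Pi(f),\qquad D_n=\int_\F\frac{p_f}{p_{f_0}}(X)\,d\Pi(f).
\]
Both $f_0$ and $\Pi$ may depend on $n$. We set $KL(f_0,f)=\E_0\log(p_{f_0}/p_f)$.

\subsection{Posterior convergence rates for $d_n$ and $\L_2$-metrics}
\begin{theorem}\label{th:dn}
Let $\e_n\to0$ with $n\e_n^2\to\infty$. Assume that there are $c_1>0$ and, for every $t>0$, sets $\F_{n,t}\subset\F$ and a constant $C_t$ such that, for $n$ large enough,
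\begin{itemize}
\item[(i)] $\Pi\big(KL(f_0,f)\le c_1n\e_n^2\big)\ge e^{-c_1n\e_n^2}$;
\item[(ii)] $\Pi(\F_{n,t}^c)\le e^{-tn\e_n^2}$;
\item[(iii)] $\log\mathcal N(\e_n,\F_{n,t},\|\cdot\|_*)\le C_tn\e_n^2$.
\end{itemize}
Then, for any $w_n\to\infty$,
\[
\E_0\big[\Pi\big(d_n(f,f_0)>w_n\e_n\,|\,X\big)\big]=o(1).
\]
\end{theorem}

These are conditions of the type used by \citet{GV}. They require neither isotropy nor stationarity. The distance $d_n$ depends on the data, and the next result removes this dependence under no further assumption.

\begin{theorem}\label{th:L2}
Under the assumptions of Theorem~\ref{th:dn}, there is $C$ such that, for any $w_n\to\infty$,
\[
\E_0\big[\Pi\big(\|g-g_0\|_2>w_n\e_n\ \text{ or }\ \|z-z_0\|_n>w_n\e_n+C\|g-g_0\|_b\,\big|\,X\big)\big]=o(1).
\]
\end{theorem}

\begin{remark}\label{rem:range}
If $g$ and $g_0$ equal $1$ outside a fixed ball, then $\|g-g_0\|_b\le C\|g-g_0\|_2$, so the activity is also recovered at the rate $\e_n$.
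\end{remark}

\begin{remark}
One should not expect $KL(f_0,f)\le Cn\|f-f_0\|_*^2$ at a first-order phase transition. Lemma~\ref{lem:KL} gives two bounds for checking (i) that hold at all temperatures. The first is linear in $f-f_0$. The second is quadratic when $g-g_0$ is almost orthogonal to smooth functions.
\end{remark}

\subsection{Minimax rates}
Let $\alpha\in(0,\infty]$, $\beta>0$, $\tau>\gamma$ and $B>1$. As $\gamma>d$ is arbitrary, every $\tau>d$ is covered. Let $\F(\alpha,\beta)$ be the set of $f\in\F$ such that $g-1\in\mathcal H(\beta,\tau,B)$ and $z(x)=\zeta(x/n^{1/d})$ with $\|\zeta\|_{C^\alpha([0,1]^d)}\le B$. For $\alpha=\infty$, the last condition is replaced by the requirement that $\zeta$ be constant. Put
\[
\rho_n=n^{-\beta/(2\beta+1)}+n^{-\alpha/(2\alpha+d)},\qquad \kappa=1-\frac{\gamma}{2\tau-d}>0.
\]

\begin{theorem}\label{th:minimax}
\begin{itemize}
\item[(i)] There is an estimator $(\hat\zeta,\hat g)$ such that, for all $f\in\F(\alpha,\beta)$,
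\[
\E_f\|\hat g-g\|_2^2\le C\rho_n^2,\qquad \E_f\|\hat\zeta-\zeta\|_2^2\le C\rho_n^{2\kappa}.
\]
For the subclass where $g=1$ outside a fixed ball, the statement holds with $\kappa=1$.
\item[(ii)] Let $(z_0,g_0)\in\F(\alpha,\beta)$, with $z_0$ constant and $g_0-1\in\mathcal H(\beta,\tau,B/2)$. Suppose that $g_0$ is bounded away from $\underline g$ and $\bar g$ on some annulus. Then, with $c$ depending also on $g_0$,
\[
\inf_{\hat g}\sup_f\E_f\|\hat g-g\|_2^2\ge c\,n^{-2\beta/(2\beta+1)},
\]
where the supremum is over $f=(z_0,g)\in\F(\alpha,\beta)$ with $\|g-g_0\|_\infty\le n^{-\beta/(2\beta+1)}$.
\item[(iii)] Under (S1), $\inf_{\hat\zeta}\sup_{f=(z,1)\in\F(\alpha,\beta)}\E_f\|\hat\zeta-\zeta\|_2^2\ge c\,n^{-2\alpha/(2\alpha+d)}$.
\end{itemize}
\end{theorem}

Thus the minimax rate for $g$ is $n^{-\beta/(2\beta+1)}$ as soon as $\alpha\ge\beta d$, and in particular when the activity is an unknown constant. Part (iii) is the classical bound for Poisson processes. Together with (ii), it shows that $\rho_n$ is the minimax rate for $(\zeta,g)$ in repulsive models of finite range.

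\begin{theorem}\label{th:infinite}
Let $\P$ be a Gibbs measure on $\R^d$ for $(z,g)$, where $z:\R^d\to[1/L,L]$ and $(z_{|W},g)\in\F(\alpha,\beta)$, such that $\sup_k\E N(Q_k)^2<\infty$. There is an estimator based on $X\cap W$ that satisfies the bounds of Theorem~\ref{th:minimax}(i), uniformly over all such $\P$, with $\rho_n$ replaced by $\rho_n+n^{1-\tau/d}$ and with the loss for $\zeta$ computed on $[1/3,2/3]^d$. Under (S1), the maximal risk $\E\|\hat g-g\|_2^2$ of any estimator over these $\P$ is at least $c\,n^{-2\beta/(2\beta+1)}$.
\end{theorem}

The extra term is negligible when $\tau\ge3d/2$, which includes the $(12,6)$ Lennard-Jones model for $d\le4$. The measure $\P$ need not be stationary or ergodic.

\subsection{Examples of prior models}\label{sec:priors}
In both examples the activity is constant, with a uniform prior on $[1/L,L]$ independent of $g$.

\subsubsection{Piecewise polynomial prior}
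Fix an integer $p\ge1$ and let $j_n=\lceil2\log_2n\rceil$. Cut each of $\mathcal A_0,\dots,\mathcal A_{j_n}$ into $J$ annuli of equal width. Let $V_J$ be the space of functions that are polynomials in $|x|$ of degree at most $p$ on each annulus and vanish for $|x|\ge2^{j_n}$.

Draw $J\ge1$ with probability proportional to $e^{-J\log^2n}$. Then draw $v-1\in V_J$ with independent coordinates, uniform on $[-n,n]$, in an $\L_2(\R^d)$-orthonormal basis. Let $\mathrm{cl}_x$ be the projection of $\R$ onto the interval $[\max(\underline g(x)^{1/2},1/n),\bar g(x)^{1/2}]$, and set
\[
g(x)=\mathrm{cl}_x(v(x))^2\ \text{ for }|x|<2^{j_n},\qquad g(x)=1\ \text{ otherwise}.
\]

\begin{cor}\label{cor:poly}
Let $f_0\in\F$ have constant activity, and let $\sqrt{g_0}-1\in\mathcal H(\beta,\tau,B)$ with $0<\beta\le p$ and $\tau\ge\max(\gamma,d+\beta,3d/2)$. Then, for any $w_n\to\infty$,
\[
\E_0\big[\Pi\big(\|g-g_0\|_2>w_nn^{-\beta/(2\beta+1)}\log n\,|\,X\big)\big]=o(1).
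\]
\end{cor}
The prior does not depend on $\beta$, $\tau$ or $B$.

\subsubsection{Step functions with random radii}
Assume (S1), and fix $J\ge1$ and $R_0>0$ with $L\ge(1+R_0)^\gamma$. Let $g(x)=\vartheta_i$ for $t_{i-1}\le|x|<t_i$, $1\le i\le J$, and $g(x)=1$ for $|x|\ge t_J$, where $t_0=0$. Under the prior, the $\vartheta_i$ are independent and uniform on $[0,1]$, and $t_1<\dots<t_J$ is an independent ordered uniform sample of $[0,R_0]$.

\begin{cor}\label{cor:step}
If $f_0$ has this form, then for any $w_n\to\infty$,
\[
\E_0\big[\Pi\big(|z-z_0|+\|g-g_0\|_2>w_n\sqrt{\log n/n}\,|\,X\big)\big]=o(1).
\]
In the Strauss model $J=1$, with $\vartheta_1^0<1$ and $t_1^0>0$, we also have $\E_0[\Pi(|t_1-t_1^0|>w_n\log n/n\,|\,X)]=o(1)$.
\end{cor}

\section{Proofs of Theorems}\label{sec:proofs}
We work on the event
\[
\Omega_n=\Big\{N\Big(W\setminus\bigcup_{k\in G}Q_k\Big)\le C_0n\Big\}\cap\bigcap_{v\in\Z^d,\ |v|_\infty\le m/6}\big\{\#\{k:\ k,k+v\in G\}\ge c_0n\big\}.
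\]
By Lemma~\ref{lem:good}, $c_0$ and $C_0$ can be chosen so that $\P_f(\Omega_n^c)\le Ce^{-cn}$ for all $f\in\F$. The lemmas of Section~\ref{sec:technical} do not rely on any other part of the proofs.

\subsection{Proof of Theorem~\ref{th:dn}}
Let $\Pi'$ be the prior conditioned on the set in (i). By Jensen's inequality,
\[
\log D_n\ge-c_1n\e_n^2-\int\log(p_{f_0}/p_f)\,d\Pi'(f).
\]
Since $\E_0[\log(p_{f_0}/p_f)]_+\le KL(f_0,f)+1$, Markov's inequality gives, for fixed $t>0$,
\begin{equation}\label{denom}
\P_0\big(D_n<e^{-(c_1+t)n\e_n^2}\big)\le(c_1+1)/t.
\end{equation}
Put $t_1=c_1+t+1$. Apply Lemma~\ref{lem:est} below to an $\e_n$-net of $\F_{n,t_1}$ to which $f_0$ has been added. By (iii), there are an estimator $\hat f$ and a constant $M=M(t)$ such that
\[
\P_f\big(\Omega_n,\ d_n(\hat f,f)>M\e_n\big)\le Ce^{-t_1n\e_n^2}\qquad\text{for all }f\in\F_{n,t_1}\cup\{f_0\}.
\]
Consider the test $\phi=\1\{d_n(\hat f,f_0)>M\e_n\}$. If $\phi=0$ and $d_n(f,f_0)>2M\e_n$, then $d_n(\hat f,f)>M\e_n$. Moreover $\E_0[\1_E\,p_f/p_{f_0}]\le\P_f(E)$ for every event $E$. By Fubini's theorem and (ii),
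\begin{align*}
\E_0\big[\Pi(d_n(f,f_0)>2M\e_n|X)\big]
&\le\P_0(\Omega_n^c)+\E_0[\phi\1_{\Omega_n}]+\frac{c_1+1}t+e^{(c_1+t)n\e_n^2}(1+C)e^{-t_1n\e_n^2}\\
&=\frac{c_1+1}t+o(1).
\end{align*}
Since $w_n\ge2M$ eventually and $t$ is arbitrary, the theorem follows.\qed

\subsection{Construction of tests}\label{sec:tests}
Let $\G$ be the $\sigma$-field generated by $G$ and $X\setminus\bigcup_{k\in G}Q_k$, so that $\Omega_n\in\G$. For $k\in G$, put $\sigma_k=X\cap Q_k$. Replacing $\sigma_k$ by another element of $\mathcal S_k$ does not change $G$. Hence, given $\G$, the vector $(\sigma_k)_{k\in G}$ has a density on $\prod_{k\in G}\mathcal S_k$ proportional to $p_f$. Given $\G$ and $(\sigma_j)_{j\ne k}$, the density of $\sigma_k$ is $q_k^f/Z_k^f$, where $Z_k^f=\langle q_k^f,1\rangle_k$. We write $\E^k$ for the corresponding expectation.

For $x\in Q_k$ and $y\in Q_j$ we have $b(x-y)\le Cb(j-k)$. Thus $\sum_{y\in X\cap W}b(x-y)\le C$ when $x$ lies in a good cell. For $|x|\ge R$ we have $1/2\le g(x)\le3/2$ and $|\log g(x)|\le2Lb(x)$. Write $a_f(x)=q_k^f(\{x\})$ for $x\in Q_k^\circ$. Then $q_k^f(\emptyset)=1$ and $q_k^f(\{x,y\})=a_f(x)a_f(y)g(x-y)$, and for $k\in G$:
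\begin{gather}
c\le a_f\le C,\qquad q_k^f\le C,\qquad 1\le Z_k^f\le C;\label{F1}\\
\text{changing $\sigma_j$, $j\in G\setminus\{k\}$, changes $q_k^f$ and $Z_k^f$ by at most $Cb(j-k)$.}\label{F2}
\end{gather}

Now fix $f_1,f_2\in\F$ and set
\[
\Delta=g_2-g_1,\qquad u=\1_{|\cdot|\ge R}\log\frac{g_2}{g_1},\qquad r=\log\frac{a_{f_2}}{a_{f_1}},\qquad \nu^2=\iint_{Q_0^\circ\times Q_0^\circ}\Delta(x-y)^2dxdy.
\]
We have $\frac23|\Delta|\le|u|\le2|\Delta|\le4Lb$ on $\{|x|\ge R\}$. For $x\in Q_k^\circ$ and $k\in G$,
\begin{equation}\label{affine}
r(x)=r_0(x)+\sum_{j\in G\setminus\{k\}}u_j(x),\qquad u_j(x)=\sum_{y\in\sigma_j}u(x-y),
\end{equation}
where $r_0$ is $\G$-measurable, $|r_0|\le C$ and $|u_j(x)|\le Cb(j-k)$.

By \eqref{F1}, the difference $q_k^{f_2}-q_k^{f_1}$ at $\{x\}$ is $r(x)$ times a factor in $[c,C]$. At $\{x,y\}$ it is $a_{f_1}(x)a_{f_1}(y)\Delta(x-y)+O(|r(x)|+|r(y)|)$. Therefore
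\begin{equation}\label{equiv}
c\Big(\int_{Q_k^\circ}r^2+\nu^2\Big)\le|q_k^{f_2}-q_k^{f_1}|_k^2\le C\Big(\int_{Q_k^\circ}r^2+\nu^2\Big).
\end{equation}
The Cauchy--Schwarz inequality gives $(r-\log(z_2/z_1))^2(x)\le C\sum_{y\in X\cap W}(\Delta^2/b)(x-y)$ in good cores. On $\Omega_n$ we have $N(W)\le Cn$. Integrating and using \eqref{equiv}, we get on $\Omega_n$
\begin{equation}\label{upper}
d_n(f_1,f_2)\le C\|f_1-f_2\|_*,\qquad \frac1n\sum_{k\in G}\int_{Q_k^\circ}(z_1-z_2)^2\le Cd_n^2(f_1,f_2)+C\|\Delta\|_b^2.
\end{equation}

Define $h_k$ on $\mathcal S_k$ by $h_k(\emptyset)=0$, $h_k(\{x\})=r(x)$ and $h_k(\{x,y\})=c_*\Delta(x-y)$. Then
\[
\langle h_k,q_k^{f_2}-q_k^{f_1}\rangle_k\ge c\int_{Q_k^\circ}r^2+cc_*\nu^2-Cc_*\nu\Big(\int_{Q_k^\circ}r^2\Big)^{1/2}.
\]
Fixing $c_*>0$ small enough and using \eqref{equiv}, we obtain
\begin{equation}\label{direction}
\langle h_k,q_k^{f_2}-q_k^{f_1}\rangle_k\ge c|q_k^{f_2}-q_k^{f_1}|_k^2,\qquad |h_k|_k\le C|q_k^{f_2}-q_k^{f_1}|_k.
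\end{equation}
Our statistic for testing $f_1$ against $f_2$, and its compensator under a third parameter $f$, are
\[
T(f_1,f_2)=\sum_{k\in G}\big[h_k(\sigma_k)-\1_{\sigma_k=\emptyset}\langle h_k,q_k^{f_1}\rangle_k\big],\qquad
\Lambda_f(f_1,f_2)=\sum_{k\in G}\frac{\langle h_k,q_k^f-q_k^{f_1}\rangle_k}{Z_k^f}.
\]
By \eqref{F1}, \eqref{direction} and the Cauchy--Schwarz inequality, there is $c_2>0$ such that
\begin{equation}\label{drift}
c_2d_n^2(f_1,f_2)-Cd_n(f_1,f_2)d_n(f,f_2)\le\frac{\Lambda_f(f_1,f_2)}n\le Cd_n(f_1,f_2)d_n(f,f_1).
\end{equation}

\begin{lemma}\label{lem:exp}
For all $f,f_1,f_2\in\F$ and $|\theta|\le1$,
\[
\E_f\Big[\exp\Big(\theta(T-\Lambda_f)(f_1,f_2)-C\theta^2n\big(d_n^2(f_1,f_2)+\|g_1-g_2\|_2^2\big)\Big)\,\Big|\,\G\Big]\le1.
\]
\end{lemma}

\begin{proof}
We work conditionally on $\G$. Let $I\subset G$. For $k\in I$, define $h_k^I$ like $h_k$, with $r$ replaced by $r_0+2\sum_{j\in G\setminus I}u_j$. Put $\omega_k=|h_k^I|_k$ and
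\[
F_k=h_k^I(\sigma_k)-\1_{\sigma_k=\emptyset}\langle h_k^I,q_k^{f_1}\rangle_k-\frac{\langle h_k^I,q_k^f-q_k^{f_1}\rangle_k}{Z_k^f},\qquad F=\sum_{k\in I}F_k.
\]
Condition further on $(\sigma_j)_{j\in G\setminus I}$. The functions $h_k^I$ are then deterministic and bounded by $C$. By \eqref{F1}, $\E^kF_k=0$, $|F_k|\le C$ and $\E^kF_k^2\le C\omega_k^2$. By \eqref{F2}, changing $\sigma_k$, $k\in I$, changes $F_j$, $j\in I\setminus\{k\}$, by at most $Cb(j-k)\omega_j$.

Let a prime denote the value obtained by resampling $\sigma_k$ from its conditional law, and put $\bar\omega_k=\sum_{j\in I}b(j-k)\omega_j$. Then
\[
|F-F'|\le|F_k-F_k'|+C\bar\omega_k\le C.
\]
For $|t|\le2$, this implies $|e^{tF}-e^{tF'}|\le C|t||F-F'|\,\E^ke^{tF}$. Hence
\[
\big|\E^k[F_ke^{tF}]\big|=\tfrac12\big|\E^k[(F_k-F_k')(e^{tF}-e^{tF'})]\big|\le C|t|(\omega_k^2+\omega_k\bar\omega_k)\,\E^ke^{tF}.
\]
As $b$ is summable on $\Z^d$, we have $\sum_k\omega_k\bar\omega_k\le C\sum_k\omega_k^2$. So the conditional Laplace transform $\mathcal L$ of $F$ satisfies $|\mathcal L'(t)|\le C|t|\mathcal L(t)\sum_k\omega_k^2$. Integrating up to $t=2\theta$ and removing the extra conditioning, we get, for every $I$,
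\begin{equation}\label{fixedI}
\E_f\Big[\exp\Big(2\theta F-C\theta^2\sum_{k\in I}\omega_k^2\Big)\,\Big|\,\G\Big]\le1.
\end{equation}

Now let $I$ be a uniform random subset of $G$, independent of the $\sigma_k$. Given $k\in I$, the variables $2\cdot\1_{j\notin I}-1$, $j\ne k$, are independent random signs. By \eqref{affine}, and since $F_k$ is linear in $h_k^I$, we have $\E_I[2F]=(T-\Lambda_f)(f_1,f_2)$ and
\[
2\,\E_I\sum_{k\in I}\omega_k^2=\sum_{k\in G}|h_k|_k^2+\sum_{k\in G}\sum_{j\in G\setminus\{k\}}\int_{Q_k^\circ}u_j^2\le Cnd_n^2(f_1,f_2)+4|G|\,\|u\|_2^2.
\]
Since $|G|\le n$ and $\|u\|_2\le2\|\Delta\|_2$, the lemma follows by averaging \eqref{fixedI} over $I$ and applying Jensen's inequality.
\end{proof}

The next lemma shows that the stochastic distance is rarely much smaller than the deterministic one.

\begin{lemma}\label{lem:transfer}
For all $f,f_1,f_2\in\F$,
\begin{align}
\1_{\Omega_n}\E_f\big[e^{-nd_n^2(f_1,f_2)}\,\big|\,\G\big]&\le C\exp\big(-cn\|g_1-g_2\|_2^2\big),\label{trg}\\
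\E_f\big[\1_{\Omega_n}e^{-nd_n^2(f_1,f_2)}\big]&\le\exp\big(-cn\|z_1-z_2\|_n^2+Cn\|g_1-g_2\|_b^2\big).\label{trz}
\end{align}
\end{lemma}

\begin{proof}
Work conditionally on $\G$, and put $V=\sum_{k\in G}\int_{Q_k^\circ}r^2$. For $\theta\in[0,1]$, let $\Q_\theta$ be the law proportional to $e^{-\theta V}\P_f(\cdot|\G)$, with expectation $\E_\theta$. A superscript $(j)$ means that $\sigma_j$ is replaced by $\emptyset$. By \eqref{affine},
\[
V-V^{(j)}=\sum_{k\in G\setminus\{j\}}\int_{Q_k^\circ}u_j(2r-u_j).
\]
This quantity is bounded by $C$ in absolute value. It changes by at most $C\tilde b(i-j)$ when $\sigma_i$, $i\ne j$, is changed, where $\tilde b=b*b\ge b$ is the convolution on $\Z^d$, which is summable. Under $\Q_\theta$, the density of $\sigma_j$ given the other coordinates is proportional to $\tilde q_j=q_j^fe^{-\theta(V-V^{(j)})}$. We have $\tilde q_j(\emptyset)=1$, $\tilde q_j\le C$, and $\tilde q_j\ge c$ on singletons. Also, $\tilde q_j$ changes by at most $C\tilde b(i-j)$ when $\sigma_i$ is changed.

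Fix $k\in G$ and $x\in Q_k^\circ$. For $j\in G\setminus\{k\}$, let $\phi_j(\{y\})=u(x-y)$, with $\phi_j=0$ on the rest of $\mathcal S_j$. Set
\[
\omega_j=|\phi_j|_j,\qquad H_j=\phi_j(\sigma_j)-\1_{\sigma_j=\emptyset}\langle\phi_j,\tilde q_j\rangle_j,\qquad H=\sum_{j\in G\setminus\{k\}}H_j.
\]
Under $\Q_\theta$, $H_j$ is centred given $(\sigma_i)_{i\ne j}$, and $\E_\theta H_j^2\le C\omega_j^2$. Since $r(x)-u_j(x)$ does not depend on $\sigma_j$,
\[
\E_\theta[r(x)H_j]=\E_\theta[u_j(x)H_j]=\E_\theta[\phi_j(\sigma_j)^2]\ge c\omega_j^2.
\]
For $i\ne j$,
\[
|\E_\theta[H_iH_j]|=\big|\E_\theta[H_i(H_j-H_j^{(i)})]\big|\le C\tilde b(i-j)\omega_i\omega_j.
\]
Thus $\E_\theta H^2\le C\sum_j\omega_j^2$, and the Cauchy--Schwarz inequality yields $\E_\theta\,r(x)^2\ge c\sum_j\omega_j^2$. Integrating over $x$ and summing over $k$,
\[
-\frac d{d\theta}\log\E_f[e^{-\theta V}|\G]=\E_\theta V\ge c\sum_{k\ne j\in G}\iint_{Q_k^\circ\times Q_j^\circ}\Delta(x-y)^2dxdy.
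\]
By \eqref{equiv}, $nd_n^2(f_1,f_2)\ge c(V+|G|\nu^2)$ for some $c\le1$. Integration in $\theta$ therefore gives
\[
\E_f\big[e^{-nd_n^2(f_1,f_2)}\,|\,\G\big]\le e^{-c\Sigma},\qquad \Sigma=\sum_{k,j\in G}\iint_{Q_k^\circ\times Q_j^\circ}\Delta(x-y)^2dxdy.
\]
For every $w\in\R^d$, the set of $x\in Q_0^\circ$ such that $x-w$ lies in some core $Q_v^\circ$ has volume at least $(\ell/2)^d$, and in that case $|v|_\infty\le|w|_\infty/\ell+1$. Hence, on $\Omega_n$,
\[
\Sigma\ge c_0n\sum_{|v|_\infty\le m/6}\iint_{Q_0^\circ\times Q_v^\circ}\Delta(x-y)^2dxdy\ge cn\int_{|w|_\infty\le n^{1/d}/7}\Delta(w)^2dw.
\]
The rest of the integral of $\Delta^2\le4L^2b^2$ is at most $Cn^{1-2\gamma/d}\le C/n$. This proves \eqref{trg}.

For \eqref{trz}, put $t_k=c\int_{Q_k^\circ}(z_1-z_2)^2$. If $c$ is small, then $t_k\le1$, and \eqref{upper} gives $nd_n^2(f_1,f_2)\ge\sum_kt_k\1_{k\in G}-Cn\|\Delta\|_b^2$ on $\Omega_n$. It remains to apply Lemma~\ref{lem:good} with $v=0$.
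\end{proof}

\begin{lemma}\label{lem:est}
For every finite $\mathcal M\subset\F$ there is an estimator $\hat f=(\hat z,\hat g)$ with values in $\mathcal M$ and the following property. Let $f\in\F$, $t\ge1$ and
\[
\eta^2=\min_{f'\in\mathcal M}\|f-f'\|_*^2+\frac{\log|\mathcal M|+t}n.
\]
On $\Omega_n$, outside an event of $\P_f$-probability at most $Ce^{-t}$,
\[
d_n(\hat f,f)+\|\hat g-g\|_2\le C\eta,\qquad \|\hat z-z\|_n\le C\big(\eta+\|\hat g-g\|_b\big).
\]
\end{lemma}

\begin{proof}
Let $\hat f$ minimize over $f_1\in\mathcal M$ the criterion
\[
\Gamma(f_1)=\max_{f_2\in\mathcal M}\Big\{T(f_1,f_2)-\frac{c_2}2nd_n^2(f_1,f_2)\Big\}.
\]
We apply Markov's inequality in Lemma~\ref{lem:transfer}, and in Lemma~\ref{lem:exp} with $\pm\theta$ for a fixed $\theta\in(0,1]$, followed by a union bound. On $\Omega_n$, outside an event of probability $Ce^{-t}$, all pairs $f_1,f_2\in\mathcal M$ then satisfy
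\begin{gather}
\|g_1-g_2\|_2^2\le C(d_n^2+\eta^2),\qquad \|z_1-z_2\|_n^2\le C\big(d_n^2+\eta^2+\|g_1-g_2\|_b^2\big),\label{pairs}\\
|T-\Lambda_f|\le C\theta n\big(d_n^2+\|g_1-g_2\|_2^2\big)+2n\eta^2/\theta,\notag
\end{gather}
where $d_n$, $T$ and $\Lambda_f$ are evaluated at $(f_1,f_2)$. For $\theta$ small enough, it follows that $|T-\Lambda_f|\le\frac{c_2}4nd_n^2+Cn\eta^2$.

Let $f^*$ be a point of $\mathcal M$ closest to $f$ for $\|\cdot\|_*$. By \eqref{upper}, $d_n(f,f^*)\le C\eta$. The two sides of \eqref{drift} give
\[
\frac{\Gamma(f^*)}n\le\sup_{x\ge0}\Big(C\eta x-\frac{c_2}4x^2\Big)+C\eta^2\le C\eta^2,\qquad
\frac{\Gamma(\hat f)}n\ge\frac{c_2}4d_n^2(\hat f,f^*)-C\eta\,d_n(\hat f,f^*)-C\eta^2.
\]
Since $\Gamma(\hat f)\le\Gamma(f^*)$, we get $d_n(\hat f,f^*)\le C\eta$. The conclusion follows from \eqref{pairs} for the pair $(\hat f,f^*)$ and the triangle inequality.
\end{proof}

\subsection{Control of the denominator}
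Condition (i), on which \eqref{denom} rests, is checked with the next lemma. Here $\Delta=g-g_0$, and
\[
\Psi=g_0\log\frac{g_0}g-g_0+g\ge0,\qquad \|\Delta\|_{-\beta}=\sup\Big\{\Big|\int\Delta(x)Y(|x|)dx\Big|:\ \|Y\|_{C^\beta([0,\infty))}\le1\Big\}.
\]

\begin{lemma}\label{lem:KL}
For all $f_0,f\in\F$,
\begin{equation}\label{KL1}
KL(f_0,f)\le C\int_W|z-z_0|+Cn\big(\|\Psi\|_1+\|\Delta\|_1\big).
\end{equation}
If $z_0$ is constant, $g_0-1\in\mathcal H(\beta,\gamma,B)$ and $g$ is radial, then
\begin{equation}\label{KL2}
KL(f_0,f)\le C\int_W|z-z_0|+Cn\Big(\|\Psi\|_1+\|\Delta\|_1^2+\|\Delta\|_{-\beta}+\int_{|x|>n^{1/d}}|\Delta|\Big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\|\Psi\|_1<\infty$. Let $f_t=(1-t)f_0+tf\in\F$, and index all associated quantities by $t\in[0,1]$. We omit $X$ from $\lambda_t(x,X)$. With $S(x)=\sum_{y\in X}b(x-y)$ we have $\lambda_t(x)\le Le^{LS(x)}$, and all exponential moments of $S(x)$ are bounded by Lemma~\ref{lem:moments}. We use the Georgii--Nguyen--Zessin formula, which follows directly from \eqref{dens}:
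\[
\E_t\sum_{x\in X}\phi(x,X\setminus\{x\})=\int_W\E_t[\phi(x,X)\lambda_t(x)]dx.
\]
Applying it once and twice gives
\[
KL(f_0,f)=\int_W\log\frac{z_0}z\,\E_0\lambda_0+\frac12\iint_{W^2}(\Psi-\Delta)(x-y)\,\E_0[\lambda_0(x)\lambda_0(y)]dxdy+\log\frac{Z_f}{Z_{f_0}}.
\]
By \eqref{stab}, the $l$th term of the series defining $Z_{f_t}$ and its derivative are bounded by $(Cn)^l/l!$. Differentiating term by term,
\[
\frac d{dt}\log Z_{f_t}=\int_W\frac{z-z_0}{z_t}\,\E_t\lambda_t+\frac12I_t,\qquad I_t=\iint_{W^2}\Delta(x-y)\,\E_t[\lambda_t(x)\lambda_t(y)]dxdy.
\]
Therefore $KL(f_0,f)\le C\int_W|z-z_0|+Cn\|\Psi\|_1+\sup_t|I_t|$, and \eqref{KL1} follows.

To prove \eqref{KL2}, we first replace $\lambda_t$ by $\lambda_0$ in $I_t$. Telescoping the product gives
\[
|\lambda_t(x)-\lambda_0(x)|\le Ce^{LS(x)}\Big(|z-z_0|(x)+\sum_{w\in X}|\Delta(x-w)|\Big).
\]
The Georgii--Nguyen--Zessin formula gives $\E_t[e^{LS(x)+LS(y)}\sum_{w\in X}|\Delta(x-w)|]\le C\|\Delta\|_1$. Since $\|\Delta\|_1\le C$, the replacement costs at most $C\int_W|z-z_0|+Cn\|\Delta\|_1^2$.

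It remains to bound $\iint_{W^2}\Delta(x-y)\Theta(x,y)dxdy$, where $\Theta(x,y)=\E_t[\lambda_0(x)\lambda_0(y)]$. On the ball with centre $x$ and radius $1/2$, the $C^\beta$-norm of $g_0(\cdot-w)-1$ is at most $Cb(x-w)$. This norm is submultiplicative up to a constant. Expanding the product shows that the norm of $\lambda_0$ on the same ball is at most $Ce^{CS(x)}$. Hence $\|\Theta\|_{C^\beta}\le C$.

For a unit vector $e$ and $0\le\rho\le n^{1/d}$, the set $W\cap(W+\rho e)$ is a box. Parametrize it by $x_i=\rho(e_i)_++(n^{1/d}-\rho|e_i|)s_i$, $s\in[0,1]^d$. Then
\[
Y_e(\rho):=\frac1n\int_{W\cap(W+\rho e)}\Theta(x,x-\rho e)dx=\prod_{i=1}^d\Big(1-\frac{\rho|e_i|}{n^{1/d}}\Big)\int_{[0,1]^d}\Theta(x,x-\rho e)ds.
\]
As $x$ is affine in $\rho$ with bounded slope, $\|Y_e\|_{C^\beta}\le C$. Let $Y$ be the average of $Y_e$ over the unit sphere, extended to $[0,\infty)$ with $\|Y\|_{C^\beta}\le C$. Since $\Delta$ is radial, the integral to be bounded differs from $n\int\Delta(x)Y(|x|)dx$ by at most $Cn\int_{|x|>n^{1/d}}|\Delta|$. This proves \eqref{KL2}.
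\end{proof}

\subsection{Proof of Theorem~\ref{th:L2}}
Let $\mathcal B_n$ be the set of parameters appearing in the statement. If $C$ is large enough, Lemma~\ref{lem:transfer} with $(f_1,f_2)=(f_0,f)$ and Markov's inequality give, for each $f\in\mathcal B_n$,
\[
\P_f\big(\Omega_n,\ d_n^2(f,f_0)\le w_n\e_n^2\big)\le Ce^{(w_n-cw_n^2)n\e_n^2}.
\]
Using \eqref{denom} and the same change of measure as in the proof of Theorem~\ref{th:dn},
\[
\E_0[\Pi(\mathcal B_n|X)]\le\E_0\big[\Pi(d_n(f,f_0)>\sqrt{w_n}\,\e_n|X)\big]+\P_0(\Omega_n^c)+\frac{c_1+1}t+Ce^{(c_1+t+w_n-cw_n^2)n\e_n^2}.
\]
The first term is $o(1)$ by Theorem~\ref{th:dn}. We conclude by letting $n\to\infty$ and then $t\to\infty$.\qed

\subsection{Proof of Theorem~\ref{th:minimax}}
We use two classical facts. First, the $\e$-entropy of the unit ball of $C^\beta([0,1]^l)$ for the supremum norm is at most $C\e^{-l/\beta}$ for all $\e>0$ \citep[Theorem~2.7.1]{VW}.

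The second follows from the Varshamov--Gilbert bound and \citet[Theorem~2.7]{Tsybakov}. Let laws $\P_\theta$ be indexed by $\theta\in\{0,1\}^J$, with $J$ large. Suppose that the squared $\L_2$-distance between the parameters of $\P_\theta$ and $\P_{\theta'}$ is at least $\e^2/J$ times the Hamming distance between $\theta$ and $\theta'$. Suppose also that $KL(\P_\theta,\P_{(0,\dots,0)})\le a_0J$ for all $\theta$, where $a_0>0$ is a small absolute constant. Then the minimax squared $\L_2$-risk is at least $c\e^2$.

{\it Part (i).} On $\mathcal A_j$, the radial profile of $g-1$, rescaled to the unit interval, has $C^\beta$-norm at most $C2^{-j\tau}$. Cover these profiles in supremum norm with accuracy $\e2^{-j\gamma}$. The total entropy is at most
\[
C\sum_{j\ge0}\big(2^{-j(\tau-\gamma)}/\e\big)^{1/\beta}\le C\e^{-1/\beta}.
\]
The error is at most $C\e b$ pointwise, hence at most $C\e$ in $\|\cdot\|_b$. The activities contribute an entropy $C\e^{-d/\alpha}$, or $C\log(1/\e)$ if $\alpha=\infty$. So $\F(\alpha,\beta)$ contains a $C\rho_n$-net $\mathcal M$ for $\|\cdot\|_*$ with $\log|\mathcal M|\le Cn\rho_n^2$.

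We integrate the tail bound of Lemma~\ref{lem:est}. Since the losses are bounded and $\P_f(\Omega_n^c)\le Ce^{-cn}$,
\[
\E_f\|\hat g-g\|_2^2\le C\rho_n^2,\qquad \E_f\|\hat z-z\|_n^2\le C\rho_n^2+C\,\E_f\|\hat g-g\|_b^2.
\]
For every $t>0$, we have $\|\hat g-g\|_b^2\le(1+t)^\gamma\|\hat g-g\|_2^2+Ct^{d+\gamma-2\tau}$. Optimizing in $t$ gives $\|\hat g-g\|_b^2\le C\|\hat g-g\|_2^{2\kappa}$, whose mean is at most $C\rho_n^{2\kappa}$. In the finite range case we take $\mathcal M$ inside the subclass and use Remark~\ref{rem:range}.

Finally, if $\alpha<\infty$, then on each cell $\hat z-z$ is within $Cn^{-\alpha/d}\le C\rho_n$ of a polynomial of degree less than $\alpha$. The norms of $\L_2(Q_k)$ and $\L_2(Q_k^\circ)$ are equivalent on such polynomials. Hence $\|\hat\zeta-\zeta\|_2\le C\|\hat z-z\|_n+C\rho_n$, which is also clear for $\alpha=\infty$.

{\it Part (ii).} Let the annulus be $\{r_1\le|x|\le r_2\}$ with $r_1>0$, and let $J=\lceil n^{1/(2\beta+1)}\rceil$. Take a smooth $\chi\ne0$, supported in $(0,1)$ and orthogonal to the polynomials of degree at most $\beta$. For $\theta\in\{0,1\}^J$, set
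\[
\Delta_\theta(x)=aJ^{-\beta}|x|^{1-d}\sum_{i=1}^J\theta_i\,\chi\Big(J\frac{|x|-r_1}{r_2-r_1}-i+1\Big),\qquad f_\theta=(z_0,g_0+\Delta_\theta).
\]
For $a>0$ small, all the $f_\theta$ belong to the set in the statement, and the separation condition holds with $\e^2=ca^2J^{-2\beta}$. In polar coordinates, a Taylor expansion of $Y$ on each of the $J$ intervals gives $\|\Delta_\theta\|_{-\beta}\le CaJ^{-2\beta}$.

Apply \eqref{KL2} with $f_\theta$ as the first argument. As $g_0$ is bounded away from $0$ on the annulus, $\|\Psi\|_1+\|\Delta_\theta\|_1^2\le Ca^2J^{-2\beta}$. So $KL(f_\theta,(z_0,g_0))\le CanJ^{-2\beta}\le CaJ$, which is less than $a_0J$ for $a$ small.

{\it Part (iii).} Take $g=1$, and perturb $\zeta=1$ by $J^d$ disjoint smooth bumps of width $1/J$ and height $aJ^{-\alpha}$, with $J=\lceil n^{1/(2\alpha+d)}\rceil$. The processes are Poisson, with divergences at most $Ca^2nJ^{-2\alpha}\le Ca^2J^d$, and the second fact applies. For $\alpha=\infty$, the two constant activities $1$ and $1+n^{-1/2}$ have bounded divergence, which gives the bound $c/n$.\qed

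\subsection{Proof of Theorem~\ref{th:infinite}}
Let $W'=n^{1/d}[1/3,2/3)^d$, which is a union of cells. We keep in $G$, and in the norm $\|\cdot\|_n$, only the cells contained in $W'$. The quantities $G$, $q_k^f$, $d_n$ and $T$ are functions of $X\cap W$. Lemmas~\ref{lem:moments} and~\ref{lem:good} cover this setting. The $\sigma$-field $\G$ now also contains $X\setminus W$. Define
\[
\tilde z(x)=z(x)\prod_{y\in X\setminus W}g(x-y)\quad(x\in W'),\qquad \Xi=\sup_{x\in W'}\sum_{y\in X\setminus W}(1+|x-y|)^{-\tau}.
\]
Then $|\log(\tilde z/z)|\le2B\Xi$. By Lemma~\ref{lem:moments} and Minkowski's inequality, $\P(\Xi>1)\le\E\,\Xi^2\le Cn^{2-2\tau/d}$.

Given $\G$, the law of $(\sigma_k)_{k\in G}$ is exactly the one described in Section~\ref{sec:tests}, for the $\G$-measurable parameter $\tilde f=(\tilde z,g)$. On $\{\Xi\le1\}$ this parameter satisfies \eqref{F1} and \eqref{F2}. Lemma~\ref{lem:exp} and \eqref{trg} use only this conditional law, so they hold on $\{\Xi\le1\}$, with $\Lambda_{\tilde f}$ in place of $\Lambda_f$. Inequality \eqref{trz} uses only \eqref{upper} and Lemma~\ref{lem:good}, so it holds under $\P$.

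On $\{\Xi\le1\}$ we also have $d_n(\tilde f,f)\le C\Xi$. The proof of Lemma~\ref{lem:est} therefore gives its conclusion on $\Omega_n\cap\{\Xi\le1\}$, with $\eta+\Xi$ in place of $\eta$. The upper bounds follow as in Theorem~\ref{th:minimax}(i).

For the lower bound, take $z=1$ and $g_\theta(x)=1-aJ^{-\beta}\sum_{i\le J}\theta_i\chi(J(|x|-1)-i+1)$. Here $J=\lceil n^{1/(2\beta+1)}\rceil$, and $\chi\ge0$ is a nonzero smooth function supported in $(0,1)$. These interactions are repulsive and of finite range, so each has a stationary Gibbs measure $\P_\theta$ \citep{Dereudre}. For $\theta=0$ it is the Poisson process $\pi$ of intensity one.

Let $F>0$ be the density of $X\cap W$ under $\P_\theta$ with respect to $\pi$. The modified logarithmic Sobolev inequality of \citet{Wu} states that
\[
\E_\pi[F\log F]\le\int_W\E_\pi\Big[F(X)\,\Phi\Big(\frac{F(X\cup\{x\})}{F(X)}\Big)\Big]dx,\qquad \Phi(t)=t\log t-t+1\le(t-1)^2.
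\]
By the Georgii--Nguyen--Zessin formula, the ratio equals $\E_\theta[\lambda_\theta(x,X)\,|\,X\cap W]$. Moreover $0\le1-\lambda_\theta(x,X)\le CaJ^{-\beta}N(\{y:|y-x|\le2\})$, and these counts have bounded second moments because $\lambda_\theta\le1$. The divergence is thus at most $Ca^2nJ^{-2\beta}\le Ca^2J$, and we conclude as in Theorem~\ref{th:minimax}(ii).\qed

\subsection{Technical lemmas}\label{sec:technical}
In this section $\P$ is either $\P_f$ or a measure as in Theorem~\ref{th:infinite}. A {\it tilt} of $\P$ is a law $\Q$ proportional to $e^{-Y}\P$, where $Y$ is a bounded function of $X$ that changes by at most $3$ when one point is added. For a bounded set $O$, the conditional density of $X\cap O$ under a tilt, evaluated at $s$, is at most
\begin{equation}\label{tilt}
\Q(N(O)=0\,|\,X\setminus O)\;e^{3|s|}\,\lambda_f(s,X\setminus O).
\end{equation}

\subsubsection{Control of the number of points in a cell}
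Let $M_i$ be the number of points of a configuration in $\delta(i+[0,1)^d)$. Under (S1), set $\delta=1$, $A=0$ and $\psi=0$. In both cases, $\log g(x-y)$ is at most $-A$ if $x$ and $y$ lie in the same small cube, and at most $\psi_{i-j}$ if they lie in the cubes $i$ and $j$. Since $2M_iM_j\le M_i^2+M_j^2$ and $\sum_j\psi_j=A/4$, every finite configuration $s$ satisfies
\begin{equation}\label{stab}
\prod_{\{x,y\}\subset s}g(x-y)\le\exp\Big(\frac A2|s|-\frac A4\sum_iM_i^2\Big).
\end{equation}
The next lemma is a uniform version of bounds of \citet{Ruelle}. We prove it by the one-cell method of \citet{KPR}.

\begin{lemma}\label{lem:moments}
Every tilt $\Q$ of $\P$ satisfies $\sup_k\E_\Q N(Q_k)^2\le C$. Moreover, for every $t>0$, the quantity $\E_f\exp(t\sum_{y\in X}b(x-y))$ is bounded uniformly in $n$, $x$ and $f\in\F$.
\end{lemma}

\begin{proof}
Condition on the configuration outside the $i$th small cube. By \eqref{tilt},
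\[
\Q(M_i=l\,|\,\cdot)\le\frac{C^l}{l!}\exp\Big(-\frac A2l^2+l\sum_{j\ne i}\psi_{i-j}M_j\Big)\le\frac{C^l}{l!}\exp\Big(-\frac A4l^2+\frac12\sum_{j\ne i}\psi_{i-j}M_j^2\Big).
\]
Under (S1), this bounds all exponential moments of $M_i$. Under (S2), it gives
\begin{equation}\label{onecell}
\E_\Q\big[e^{AM_i^2/4}\,\big|\,\cdot\big]\le C\exp\Big(\sum_{j\ne i}\frac{2\psi_{i-j}}A\cdot\frac{AM_j^2}4\Big),\qquad\text{where }\sum_j\frac{2\psi_j}A=\frac12.
\end{equation}
By Jensen's inequality, $\sup_i\E_\Q M_i^2\le C+\frac12\sup_i\E_\Q M_i^2$. This supremum is finite, so it is at most $2C$, and the first claim follows.

For $\Q=\P_f$, the number $U=\max_i\E_fe^{AM_i^2/4}$ is finite by \eqref{stab}. H\"older's inequality in \eqref{onecell} gives $U\le C\sqrt U$. So in both cases all exponential moments of the $M_i$ are uniformly bounded. Finally, $\sum_yb(x-y)$ is at most a constant times a convex combination of the $M_i$, and Jensen's inequality gives the second claim.
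\end{proof}

\subsubsection{Control of the number of good cells}
Call a cell {\it admissible} if it lies in $W$, or in $W'$ in the setting of Theorem~\ref{th:infinite}.

\begin{lemma}\label{lem:good}
There are $K$ and $c$ such that, for all $v\in\Z^d$ and all weights $t_k\in[0,1]$,
\[
\E\exp\Big(-\sum_kt_k\1_{k,k+v\in G}\Big)\le\exp\Big(-c\sum_kt_k\Big),
\]
where the sums are over the $k$ for which $Q_k$ and $Q_{k+v}$ are admissible. Moreover, $\P(\Omega_n^c)\le Ce^{-cn}$ for suitable $c_0$ and $C_0$.
\end{lemma}

\begin{proof}
Put $O_k=Q_k\cup Q_{k+v}$ and
\[
U_k=\sum_{j\notin\{k,k+v\}}\big(b(j-k)+b(j-k-v)\big)N(Q_j),\qquad \xi_k=\Big(1-N(O_k)-\frac{U_k}K\Big)_+,\qquad Y=\sum_kt_k\xi_k.
\]
Then $\xi_k\le\1_{k,k+v\in G}$. If $K\ge2\sum_jb(j)$, adding a point changes $Y$ by at most $3$. So the law $\Q_\theta\propto e^{-\theta Y}\P$ is a tilt for $\theta\in[0,1]$. By Lemma~\ref{lem:moments}, $\E_{\Q_\theta}U_k$ is bounded by a constant that does not depend on $K$. We fix $K$ so large that $\Q_\theta(U_k\le K/2)\ge1/2$.

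The variable $U_k$ is a function of $X\setminus O_k$. On $\{U_k\le K/2\}$, \eqref{stab} gives $\lambda_f(s,X\setminus O_k)\le C^{|s|}$ for $s\subset O_k$. Integrating \eqref{tilt} in $s$ shows that $O_k$ is then empty with conditional probability at least $c$, in which case $\xi_k\ge1/2$. Thus $\E_{\Q_\theta}\xi_k\ge c$, and
\[
\log\E e^{-Y}=-\int_0^1\E_{\Q_\theta}Y\,d\theta\le-c\sum_kt_k.
\]
This proves the first claim.

For $|v|_\infty\le m/6$, the sums have at least $(m/6)^d\ge cn$ terms. Take $t_k=1$ and use Markov's inequality with a union bound over $v$. For $c_0$ small, the second condition in $\Omega_n$ fails with probability at most $Ce^{-cn}$.

For the first condition, let $Y'=\min(N(W),C_0n)$. The laws proportional to $e^{\theta Y'}\P$, $\theta\in[0,1]$, are tilts. Differentiating in $\theta$ and using Lemma~\ref{lem:moments} gives $\log\E e^{Y'}\le Cn$, with $C$ independent of $C_0$. Hence $\P(N(W)>C_0n)\le e^{-n}$ for $C_0=C+1$.
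\end{proof}

\subsection{Proofs of results of Section~\ref{sec:priors}}
In both proofs we check the assumptions of Theorem~\ref{th:dn} and apply Theorem~\ref{th:L2}. The elementary bound $t\log t-t+1\le C(1+\log_+t)(\sqrt t-1)^2$ gives
\begin{equation}\label{psi}
\Psi\le C\log n\,(\sqrt g-\sqrt{g_0})^2\qquad\text{whenever }g\ge n^{-2}.
\end{equation}

\subsubsection{Proof of Corollary~\ref{cor:poly}}
Let $\e_n=n^{-\beta/(2\beta+1)}\log n$. We have $\dim V_J\le CJ\log n$. Since $2^{j_n}\le2n^2$, the map $v\mapsto g$ is $n^C$-Lipschitz from $\|\cdot\|_2$ to both $\|\cdot\|_b$ and $\|\cdot\|_1$. Conditions (ii) and (iii) therefore hold for $\F_{n,t}=\{J\le\lceil tn\e_n^2/\log^2n\rceil\}$.

For (i), fix $J=\lceil n^{1/(2\beta+1)}\rceil$, so that $n^{-1/2}\le CJ^{-\beta}$. We construct an approximation of $s_0=\sqrt{g_0}$ that respects the envelopes and has almost the same projection on $V_J$. Let $\tilde s=\max(s_0,1/n)$. It satisfies $\mathrm{cl}_x(\tilde s(x))=\tilde s(x)$, and it differs from $s_0$ only on $\{|x|<R\}$, by at most $1/n$.

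Fix $j\le j_n$ and work in $\L_2(\mathcal A_j)$, with $\mathsf P$ the orthogonal projection on the restriction of $V_J$. By Taylor's formula there is $v_0\in V_J$ with
\[
\|v_0-\tilde s\|\le Ce_j,\qquad e_j:=2^{j(d/2-\tau)}J^{-\beta}.
\]
Let $v\in V_J$ minimize the convex coercive functional
\[
\int_{\mathcal A_j}\Big(\int_0^{v(x)}\mathrm{cl}_x(t)dt-v(x)\tilde s(x)\Big)dx+\frac1{2n}\|v-v_0\|^2,
\]
and put $s(x)=\mathrm{cl}_x(v(x))$. The first-order condition is $\mathsf P(s-\tilde s)=-(v-v_0)/n$. Since $\mathrm{cl}_x$ is a projection on an interval containing $\tilde s(x)$, we have $(s-\tilde s)^2\le(s-\tilde s)(v-\tilde s)$. Together these give
\[
\|s-\tilde s\|^2+\frac1n\|v-v_0\|^2\le\langle s-\tilde s,v_0-\tilde s\rangle.
\]
Consequently
\[
\|s-\tilde s\|\le Ce_j,\qquad \|v-v_0\|\le C\sqrt n\,e_j,\qquad \|\mathsf P(s-\tilde s)\|\le Ce_j/\sqrt n.
\]
If $\|Y\|_{C^\beta}\le1$, then on $\mathcal A_j$ the function $s_0Y(|\cdot|)$ is bounded and uniformly within $C(2^j/J)^\beta$ of $V_J$. Hence
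\[
\big|\langle s-\tilde s,s_0Y(|\cdot|)\rangle\big|\le Ce_j2^{jd/2}\big((2^j/J)^\beta+n^{-1/2}\big)\le C2^{j(d+\beta-\tau)}J^{-2\beta}\le CJ^{-2\beta}.
\]

Now assemble the shells, and let $g$ be the interaction function associated with $v$. We have $\Delta=(s-s_0)^2+2s_0(s-s_0)$ and $\int_{\mathcal A_j}|\Delta|\le C2^{j(d-\tau)}J^{-\beta}$ for $j\le j_n$. Since $\tau\ge3d/2$, we also have $\int_{|x|\ge2^{j_n}}|\Delta|\le C/n$ and $n^{1-\tau/d}\le CJ^{-\beta}$. Summing over $j$ and using \eqref{psi},
\[
\|\Psi\|_1+\|\Delta\|_1^2+\|\Delta\|_{-\beta}+\int_{|x|>n^{1/d}}|\Delta|\le CJ^{-2\beta}\log n.
\]
The left side changes by at most $Cn^2\|g-g'\|_1$ when $g$ is replaced by another $g'\ge n^{-2}$ of the model. So the bound persists when each coordinate of $v-1$ moves by at most $n^{-C}$, for $C$ large. These coordinates are $O(\sqrt n)$, so they stay in $[-n,n]$.

Since $g_0-1=2(s_0-1)+(s_0-1)^2$ belongs to $\mathcal H(\beta,\gamma,C)$, inequality \eqref{KL2} applies. If also $|z-z_0|\le1/n$, it gives $KL(f_0,f)\le Cn\e_n^2$. This set of parameters has prior mass at least $e^{-CJ\log^2n}\ge e^{-Cn\e_n^2}$, which is (i).\qed

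\subsubsection{Proof of Corollary~\ref{cor:step}}
Let $\e_n^2=\log n/n$. A grid of mesh $1/n$ on the $2J+1$ parameters is a $Cn^{-1/2}$-net for $\|\cdot\|_*$. So (ii) and (iii) hold with $\F_{n,t}$ equal to the whole model.

Consider the parameters within $2/n$ of the true ones and with all $\vartheta_i\ge1/n$. They have prior mass at least $n^{-C}$. They satisfy $\|\Delta\|_1\le C/n$ and, by \eqref{psi}, $\|\Psi\|_1\le C\log n/n$. By \eqref{KL1}, $KL(f_0,f)\le C\log n$, which gives (i). Theorem~\ref{th:L2} and Remark~\ref{rem:range} yield the first claim.

In the Strauss model, compactness and identifiability show that $\|g-g_0\|_2\to0$ forces $(\vartheta_1,t_1)\to(\vartheta_1^0,t_1^0)$. Near this point, $|g-g_0|\ge(1-\vartheta_1^0)/2$ between the two radii. Thus $|t_1-t_1^0|$ is at most a constant, depending on $f_0$, times $\|g-g_0\|_2^2$. The second claim follows from the first, applied with $\sqrt{w_n}$.\qed

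\end{document}
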